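\documentclass[12pt,a4paper]{article}
\usepackage[hmargin=25mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cD{{\mathcal D}}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Var{\operatorname{Var}}

\title{Continuity of the phase transition for\\ Gaussian permutations of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study permutations $\sigma$ of $\Z^d$, $d\ge3$, weighted by $\exp(-\alpha\sum_x\|\sigma(x)-x\|^2)$. This is the lattice model of Feynman and Kikuchi for the $\lambda$-transition of helium. We prove that its transition to infinite cycles is continuous. The temperatures $\alpha$ at which the translation averaged thermodynamic limits have infinite cycles form a nonempty, bounded, open set. At each positive boundary point of this set all cycles are finite, the density of infinite cycles tends to zero, and the susceptibility diverges. Moreover, the condensate density is continuous at every temperature, and it is positive exactly when there are infinite cycles. The Gaussian weight is not reflection positive. In place of an infrared bound we use the Heilmann--Lieb theorem to show that a state with almost maximal condensate responds to external fields like a translation invariant electrical network.
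\end{abstract}

\section{Introduction}

In 1953 Feynman \cite{Fe} reduced the $\lambda$-transition of liquid helium to a question about random permutations, and Kikuchi \cite{Ki} studied the version in which the atoms sit on a lattice. For a finite $\Lambda\subset\Z^d$, let $G_\Lambda$ be the probability on the permutations of $\Z^d$ that fix every site outside $\Lambda$ given by
\begin{equation}\label{model}
G_\Lambda(\sigma)\ \propto\ \exp\Bigl\{-\alpha\sum_{x\in\Lambda}\|\sigma(x)-x\|^2\Bigr\}.
\end{equation}
The parameter $\alpha>0$ is the temperature. For $\alpha$ above an explicit threshold, Armend\'ariz, Ferrari, Groisman and Leonardi \cite{AFGL} proved that $G_\Lambda$ converges to a Gibbs measure whose cycles are all finite. In dimension $d\ge3$, infinite cycles should appear when the temperature is lowered. The model was devised to find the nature of this transition, and the approximate computations of Feynman and of Kikuchi already disagreed about its order. We prove that the transition is continuous.

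\paragraph{Results} All results hold in every dimension $d\ge3$.

{\it Continuity of the condensate.} Allow open cycles, with a weight $h$ for each endpoint, and let $2m(\alpha)$ be the right derivative of the pressure at $h=0$. Theorem~\ref{t1} states that $m$ is continuous on the whole temperature axis.

{\it Cycles and condensate.} Theorem~\ref{t2} identifies $m^2$ with the condensate density of Penrose and Onsager \cite{PO}. It also shows that infinite cycles occur if and only if $m>0$. Thus Feynman's criterion for condensation is correct in this model at every temperature.

{\it The critical point.} Theorem~\ref{t3} concludes that there are no infinite cycles at the critical temperature, that their density vanishes continuously there, and that the susceptibility diverges. In particular the finite-cycle phase found in \cite{AFGL} extends to a closed half-line which contains the critical point.

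\paragraph{Approach} Upper semicontinuity of $m$ is a soft fact. The problem is to show that a condensate survives a small change of temperature, with no small parameter at hand. Permutations with open cycles form a monomer--dimer system, so the Heilmann--Lieb theorem \cite{HL} applies. For Gaussian weights they are also described by a complex field with a positive law. The two descriptions together bound the local size of the condensate in every weak external field. When this bound is almost attained, the transverse covariance of the field almost satisfies a resolvent identity. It then behaves as the Green function of a translation invariant network, and such a network is transient in $d\ge3$. This controls the fluctuations of the field uniformly as $h\downarrow0$.

\paragraph{Background and further prospects} Finiteness of the cycles at high temperature goes back to Gandolfo, Ruiz and Ueltschi \cite{GRU}. Betz \cite{Be} constructed limit measures at all temperatures, and Biskup and Richthammer \cite{BR} classified the Gibbs measures in $d=1$. The transition in $d=3$ was observed numerically in \cite{GRU,GLU}. In the annealed model, where the positions are averaged, the density of infinite cycles can be computed \cite{Su,BU}.

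\emph{Infinite cycles.} Reflection positivity gives long-range order for lattice permutations with suitable weights; see Taggi \cite{Ta} and Klippel, Taggi and Wu \cite{KTW}. It does not apply to \eqref{model}, since the matrix $(e^{-\alpha(i+j-1)^2})_{i,j\ge1}$ is not positive semidefinite. Without reflection positivity, order at sufficiently low temperature has been proved for the interchange process by Elboim and Sly \cite{ES} and Klippel \cite{Kl}, and for the quantum Heisenberg ferromagnet in \cite{OA1}, where zero-free polynomials also play a role. None of these results reaches the critical point. We need to know that \eqref{model} does have a transition, and we obtain this as a by-product in Section~\ref{s6}. Ueltschi \cite{Ue} discusses the relation between cycles and condensation, and argues that it can fail in other systems.

\emph{Continuity.} For the Ising model, Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved continuity using the infrared bound. The problem was recently solved for Bernoulli percolation; see \cite{pc} and the references there. Those proofs rely on reflection positivity or on independence and positive association, which are not available here. How the Lee--Yang property is related to the order of a transition is an old question, recalled in \cite{KH}. One of our steps, the second half of Proposition~\ref{block}, subtracts a squared block magnetization and continues analytically in the field. This idea appears in \cite{OA2} for the Heisenberg ferromagnet at low temperature. The main new argument of the present article is in Section~\ref{s4}.

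\emph{Uniqueness of the transition.} We do not prove that $m$ is monotone, so we do not exclude several transition points. Theorem~\ref{t3} holds at all of them.

\paragraph{Organization of the article} Section~\ref{s2} contains the definitions, the statements and a sketch of the proofs. Section~\ref{s3} studies permutations with open cycles, and Section~\ref{s4} proves the fluctuation bound. The theorems are proved in Section~\ref{s5}. Section~\ref{s6} shows that the critical temperature is positive and finite.

\section{Notation and Results}\label{s2}

Throughout, $d\ge3$. Put
\[
K(x,y)=K_\alpha(x,y):=\kappa\, e^{-\alpha\|x-y\|^2},
\]
where $\kappa=\kappa_\alpha$ makes the rows sum to one on $\Z^d$. A \emph{volume} $\Lambda$ is either the box $\Lambda_n=\{1,\dots,n\}^d$ with the restriction of $K$, or the torus $\T_n=(\Z/n\Z)^d$ with the periodization of $K$. We write $a\cdot b=\sum_xa_xb_x$, and a number stands also for the constant function.

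Let $\cM^\alpha$ be the set of weak limit points of $n^{-d}\sum_{x\in\Lambda_n}G_{\Lambda_n-x}$. We check in Section~\ref{s5} that it is a nonempty set of translation invariant Gibbs measures in the sense of \cite{AFGL}. Write $|\gamma_x|$ for the length of the cycle through $x$, and
\[
\theta(\mu):=\mu(|\gamma_0|=\infty).
\]

For $X,Y\subset\Lambda$ and functions $a,b$ on $\Lambda$, define
\[
Z[X,Y]:=\sum_{\sigma}\prod_{x\notin X}K(x,\sigma(x)),\qquad
Z(a,b):=\sum_{X,Y}Z[X,Y]\prod_{x\in X}a_x\prod_{y\in Y}b_y ,
\]
where $\sigma$ runs over the bijections from $\Lambda\setminus X$ to $\Lambda\setminus Y$. Such a bijection consists of cycles and of open arcs, which start in $Y$ and end in $X$. We write $Z_K$ to display the matrix, and $Z=Z(0,0)$. The \emph{pressure} and the \emph{order parameter} are
\[
P(\alpha,h):=\lim_{n\to\infty}n^{-d}\log Z(h,h),\qquad
m(\alpha):=\lim_{h\downarrow0}\frac{P(\alpha,h)-P(\alpha,0)}{2h}.
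\]
Both limits are shown to exist in Section~\ref{s3}. The \emph{two-point function} is
\[
g(x,y):=\frac{\partial_{a_x}\partial_{b_y}Z(a,b)}{Z(a,b)}=\frac{\partial\log Z(a,b)}{\partial K(x,y)} .
\]
At $a=b=0$ it is the relative weight of one open arc from $y$ to $x$, that is, the one-particle density matrix.

Tile $\Lambda$ by cubes of side $\ell$, starting from a corner and discarding incomplete cubes. Let $J_\ell(x,y)=\ell^{-d}$ if $x$ and $y$ lie in the same cube, and $J_\ell(x,y)=0$ otherwise. Define
\[
W_\ell:=n^{-d}\sum_{x,y}J_\ell(x,y)g(x,y).
\]
Finally, the \emph{susceptibility} is $\chi_n(\alpha):=\sum_yg(0,y)$, computed on $\T_n$ with $a=b=0$.

\begin{theorem}\label{t1}
Continuity of the condensate.

\noindent The function $m$ is continuous on $(0,\infty)$.
\end{theorem}

The next theorem expresses $m$ in terms of the original model.

\begin{theorem}\label{t2}
Cycles and condensate.

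\noindent Let $\alpha>0$ and $\mu\in\cM^\alpha$.

\noindent (i) For $a=b=0$, in boxes and on tori, $\lim_{\ell\to\infty}\limsup_{n\to\infty}|W_\ell-m(\alpha)^2|=0$.

\noindent (ii) $\theta(\mu)\le2m(\alpha)/\sqrt{\kappa_\alpha}$.

\noindent (iii) If $m(\alpha)>0$, then $\theta(\mu)>0$.
\end{theorem}

Let $\cO$ be the set of $\alpha>0$ such that $\theta(\mu)>0$ for some, and hence for all, $\mu\in\cM^\alpha$.

\begin{theorem}\label{t3}
The critical point.

\noindent The set $\cO$ is open and bounded, and contains all sufficiently small $\alpha>0$. Let $\alpha_c$ be $\sup\cO$, or any other positive boundary point of $\cO$. Then:

\noindent (i) Under every $\mu\in\cM^{\alpha_c}$, almost surely all cycles are finite.

\noindent (ii) $\sup_{\mu\in\cM^\alpha}\theta(\mu)\to0$ as $\alpha\to\alpha_c$.

\noindent (iii) $\chi_n(\alpha_c)\to\infty$. Moreover, there is $c>0$ such that $\liminf_n\chi_n(\alpha)\ge c/|\alpha-\alpha_c|$ for $\alpha$ near $\alpha_c$.
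\end{theorem}

\subsection{Sketch of the proofs}

{\it Continuity.} Suppose that $m$ drops abruptly next to $\alpha_0$. By tuning $h$ we find parameters $(\alpha,h)$ arbitrarily close to $(\alpha_0,0)$ whose magnetization is exactly $m(\alpha_0)-\delta$, with $\delta$ small. We estimate $W_\ell$ in these states in two ways. Analyticity in $h$ shows that $W_\ell$ is close to $m(\alpha_0)^2$ (Proposition~\ref{block}). A fluctuation bound, uniform in $h$, shows that $W_\ell$ is at most about $(m(\alpha_0)-\delta)^2$ (Theorem~\ref{main}). This is a contradiction.

{\it The fluctuation bound.} There are two magnetizations $p_x$ and $q_x$, one for each end of an arc. In weak, slowly varying fields, $p_xq_x$ cannot substantially exceed $m(\alpha_0)^2$. In our states it almost attains this value, so it is almost constant to second order in the fields. This is the resolvent identity. It allows us to compare the Dirichlet forms obtained by adding fields at different scales. We deduce first that conductance grows with the scale. We deduce next, from large scales down to small ones, that a large cube can pass many arcs to the background field $h$. A concavity argument turns this into a variance bound.

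{\it Cycles.} Cutting long cycles and reversing alternate arcs produces endpoints in pairs of the same type. A second permutation separates these pairs, and this bounds $\theta$ by $m$. Conversely, when $m>0$, two long arcs can be closed into a cycle at bounded cost.

\section{Permutations with open cycles}\label{s3}

\paragraph{The half-plane property} For the moment, let $K$ be any matrix with nonnegative entries. Put $\hat p_x=\partial_{a_x}\log Z(a,b)$ and $\hat q_x=\partial_{b_x}\log Z(a,b)$. For positive $a,b$, the terms of $Z(a,b)$ define a probability. Under it, $x\in X$ has probability $a_x\hat p_x$ and $\sigma(x)=y$ has probability $K(x,y)g(x,y)$. Hence
\begin{equation}\label{sum}
a_x\hat p_x+\sum_yK(x,y)g(x,y)=1=b_x\hat q_x+\sum_yK(y,x)g(y,x).
\end{equation}
Suppose that $0\le J\le AK$ entrywise, that $J$ has at most $N$ nonzero rows, and that $|s|\le1/(2A)$. Jensen's inequality and $\log(1+u)\ge u-u^2$, for $|u|\le1/2$, give
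\begin{equation}\label{jensen}
\log Z_{K+sJ}(a,b)-\log Z_K(a,b)\ge s\sum_{x,y}J(x,y)g(x,y)-A^2s^2N .
\end{equation}

The polynomial $Z(a,b)$ is the monomer--dimer partition function of a bipartite graph on two copies of $\Lambda$. The only outside result that we use is the theorem of Heilmann and Lieb \cite{HL}: \emph{the monomer--dimer partition function of a finite graph with nonnegative edge weights does not vanish when all monomer weights have positive real part.}

\begin{lemma}\label{hp}
(i) $\hat p_x$ and $\hat q_x$ are analytic and have positive real part when $\re a,\re b>0$.

\noindent (ii) $\hat p(\lambda a,b/\lambda)=\hat p(a,b)/\lambda$ and $\hat q(\lambda a,b/\lambda)=\lambda\hat q(a,b)$.

\noindent (iii) Let $a,b>0$ and $\nu\ge0$. On $t\ge0$, the function $\hat q_x(a+t\nu,b)$ is nondecreasing and concave, and $\hat p_x(a+t\nu,b)$ is nonincreasing. When $b$ is varied instead, the roles of $\hat p$ and $\hat q$ are exchanged.
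\end{lemma}

\begin{proof}
The theorem applies to $Z(a,b)$ and to $\partial_{a_x}Z(a,b)$. So $1/\hat p_x=a_x+\zeta$, where $\zeta$ does not depend on $a_x$, and this is nonzero whenever $\re a_x>0$. Thus $\re\zeta\ge0$, which proves (i). Item (ii) holds for complex $\lambda$ because $|X|=|Y|$ in every term.

Let $\im t>0$ and $\lambda=e^{i\vartheta}$, with $\vartheta$ slightly below $\pi/2$. Then $(a+t\nu)/\lambda$ and $\lambda b$ have positive real parts. Using (i), (ii) and letting $\vartheta\uparrow\pi/2$, we get $\im\hat q_x\ge0\ge\im\hat p_x$ at $(a+t\nu,b)$. A real rational function which has nonnegative imaginary part in the upper half-plane, and no pole in $[0,\infty)$, has the form $c+c't-\sum_ic_i/(t+t_i)$ with $c',c_i\ge0$ and $t_i>0$. Apply this to $\hat q_x$ and to $-\hat p_x$.
\end{proof}

Note that $\partial_{b_y}\hat p_x=g(x,y)-\hat p_x\hat q_y$. Item (iii) and the derivative of (ii) at $\lambda=1$ therefore give
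\begin{equation}\label{corr}
g(x,y)\ge\hat p_x\hat q_y,\qquad\sum_yb_y\bigl(g(x,y)-\hat p_x\hat q_y\bigr)\le\hat p_x .
\end{equation}

\paragraph{The Gaussian field and the pressure} Suppose in addition that $K$ is symmetric and positive definite, with diagonal entries at least $\kappa_0>0$. Let $\phi$ be the circular complex Gaussian vector with $E\phi_x\bar\phi_y=K(x,y)$. By Wick's formula,
\begin{equation}\label{wick}
Z(a,b)=E\prod_x(a_x+\phi_x)(b_x+\bar\phi_x).
\end{equation}
For $a=b\ge0$ this shows that $g$ is a Gram matrix, and $g(x,x)\le1/\kappa_0$ by \eqref{sum}. With \eqref{corr} we obtain
\begin{equation}\label{bounds}
g(x,y)\le1/\kappa_0,\qquad\hat p_x=\hat q_x\le\kappa_0^{-1/2}\qquad(a=b\ge0).
\end{equation}
By linear interpolation, any two such matrices $K,K'$ satisfy
\begin{equation}\label{lip}
\Bigl|\log\frac{Z_K(a,a)}{Z_{K'}(a',a')}\Bigr|\le\frac1{\kappa_0}\sum_{x,y}|K(x,y)-K'(x,y)|+\frac2{\sqrt{\kappa_0}}\sum_x|a_x-a'_x| .
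\end{equation}

We return to $K=K_\alpha$. Its Fourier transform is positive by Poisson summation. So in every volume its eigenvalues are at least some $\kappa'=\kappa'_\alpha>0$. The above applies to $K+sJ_\ell$, with $\kappa_0=\kappa/2$, for all $s\ge-s_\ell$ and some $s_\ell>0$. Negative values of $s$ are allowed because all entries of $K$ are positive. By \eqref{lip}, cutting a volume into cubes of side $L\in\ell\Z$ changes $n^{-d}\log Z$ by $O(1/L+L/n)$. Hence
\[
P_\ell(s,h):=\lim_{n\to\infty}n^{-d}\log Z_{K+sJ_\ell}(h,h)
\]
exists and is the same for boxes and tori. Again by \eqref{lip}, the convergence is locally uniform in $(\alpha,s,h)$ and the limit is continuous. We write $P(h)=P(\alpha,h)=P_\ell(0,h)$.

On the torus we also use fields coupled linearly to $\phi$. Shifting the Gaussian in \eqref{wick} gives
\[
F(a,b):=\log E\Bigl[e^{a\cdot\phi+b\cdot\bar\phi}\prod_x|\phi_x|^2\Bigr]=a\cdot Kb+\log Z(Ka,Kb).
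\]
Its gradients $p=\partial_aF$ and $q=\partial_bF$ are
\begin{equation}\label{pq}
p=Kb+K\hat p,\qquad q=Ka+K\hat q,
\end{equation}
with $\hat p,\hat q$ evaluated at $(Ka,Kb)$. We record three properties.

\smallskip\noindent (F1) The function $\cF(c):=F(c,\bar c)$ of a complex field $c$ is convex. If $|c|\le c'$, then $\cF(c)\le\cF(c')$, because $e^F$ has nonnegative Taylor coefficients.

\noindent (F2) We have $p(a,b)=q(b,a)$. By \eqref{pq}, Lemma~\ref{hp} holds for $(p,q)$.

\noindent (F3) If $a,b>0$, $|a'|\le a/2$ and $|b'|\le b/2$, then $|p_x(a+a',b+b')|\le3p_x(a,b)$. This is the Schwarz lemma for a function with positive real part. By Cauchy's estimates, derivatives of $p_x$ of order $k$, in directions bounded by $(a,b)$, are at most $C_kp_x$. The same holds for $q_x$.

\smallskip
Put $m_n:=p_x(h,h)=h+\hat p_x(h,h)$. The function $P(h)+h^2=\lim n^{-d}\cF(h)$ is convex. By Lemma~\ref{hp}(i) and Vitali's theorem it is analytic for $h>0$, and
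\begin{equation}\label{mh}
m_n\longrightarrow m(\alpha,h):=h+\tfrac12\partial_hP(\alpha,h),\qquad m(\alpha,h)\downarrow m(\alpha)\quad\text{as }h\downarrow0 .
\end{equation}
Convexity and differentiability also imply that $m(\alpha,h)$ is jointly continuous for $h>0$. In particular, $m$ is upper semicontinuous.

\paragraph{Order in large cubes} Fix $\alpha$ and define
\[
D^+_\ell:=\limsup_{s\downarrow0}\frac{P_\ell(s,0)-P(0)}s,\qquad
D^-_\ell:=\liminf_{s\downarrow0}\frac{P(0)-P_\ell(-s,0)}s .
\]
Compute $W_\ell$ at temperature $\alpha'$ with $a=b=h$. Applying \eqref{jensen} with both signs of $s$, we find
\begin{equation}\label{sandwich}
D^-_\ell\le\liminf W_\ell\le\limsup W_\ell\le D^+_\ell\qquad\text{as }(\alpha',h,n)\to(\alpha,0,\infty).
\end{equation}

\begin{proposition}\label{block}
Both $D^+_\ell$ and $D^-_\ell$ tend to $m(\alpha)^2$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
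Write $m=m(\alpha)$ and $J=J_\ell$.

\emph{Upper bound.} Let $Q$ be a cube of side $\ell$ and let $s>0$. Adding $sJ$ to $K$ on $Q$ adds to every $\phi_x$ the same independent complex Gaussian $\zeta$, with $E|\zeta|^2=s\ell^{-d}$. So the partition function of $Q$ becomes $E\,Z(\zeta,\bar\zeta)=E\,Z(|\zeta|,|\zeta|)$. By supermultiplicativity, $Z(h,h)\le\exp(\ell^dP(h))$ in $Q$. Given $m'>m$, there is $C$ with $P(h)\le P(0)+2m'h+Ch^2$ for all $h\ge0$. Cutting the volume into cubes and using Laplace's method, we get, for $s<1/C$,
\begin{equation}\label{hs}
\limsup_{\ell\to\infty}P_\ell(s,0)\le P(0)+\frac{m'^2s}{1-Cs}.
\end{equation}

We must exchange the limits in $s$ and $\ell$. Let $\langle\cdot\rangle_0$ be the law of $\phi$ tilted by $\prod_x|\phi_x|^2$, and let $U=\|JK^{-1}\phi\|^2$. The matrix $J$ is an orthogonal projection of rank at most $(n/\ell)^d$, and
\[
K^{-1}-(K+sJ)^{-1}=sK^{-1}J\,(I+sJK^{-1}J)^{-1}JK^{-1}.
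\]
Put $s'=s/(1+s/\kappa')$. Comparison of the two Gaussian densities gives
\[
(1+s/\kappa')^{-(n/\ell)^d}\langle e^{s'U}\rangle_0\le Z_{K+sJ}/Z_K\le\langle e^{sU}\rangle_0 .
\]
Since $t^{-1}\log\langle e^{tU}\rangle_0$ is nondecreasing in $t$, it follows that
\[
s'D^+_\ell\le P_\ell(s,0)-P(0)+s\ell^{-d}/\kappa'
\]
for every $s>0$. Together with \eqref{hs}, this gives $\limsup_\ell D^+_\ell\le m^2$.

\emph{Lower bound.} For small $s>0$ and $x\ge0$, put $\psi_{\ell,s}(x)=(P_\ell(-s,sx)-P(0))/s$. By \eqref{jensen} and \eqref{sandwich},
\[
\liminf_{s\downarrow0}\psi_{\ell,s}(x)\ge2mx-D^+_\ell .
\]
Now let $x\ge m$, let $\ell$ divide $n$, and let $\bar p$ be the spatial average of $\hat p$. By \eqref{corr}, $W_\ell\ge\bar p^2$ for any symmetric matrix and $a=b$. Move the two arguments of $P_\ell$ linearly, in unit time, from $(0,s(x-m))$ to $(-s,sx)$. The derivative of $n^{-d}\log Z$ along this segment is $-sW_\ell+2sm\bar p\le sm^2$. Therefore
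\[
\limsup_{s\downarrow0}\psi_{\ell,s}(x)\le2m(x-m)+m^2=2mx-m^2\qquad(x\ge m).
\]
The functions $\psi_{\ell,s}$ are uniformly Lipschitz by \eqref{bounds}. Using the upper bound on $D_\ell^+$, we can choose $s=s(\ell)$ so that $\psi_\ell:=\psi_{\ell,s(\ell)}$ converges to $2mx-m^2$ on $[m,m+1]$, and $\psi_\ell(0)+D^-_\ell\to0$. By Lemma~\ref{hp}(i), $\psi_\ell'$ extends analytically to $\re x>0$ with nonnegative real part. These extensions form a normal family whose only limit point is the constant $2m$. By bounded convergence $\psi_\ell(0)\to-m^2$. Hence $D^-_\ell\to m^2$, and $D_\ell^-\le D_\ell^+$ finishes the proof.
\end{proof}

\paragraph{Slowly varying fields} We work on $\T_n$, with Euclidean distance $|x-y|$, and put $\ell_\alpha=1+\alpha^{-1/2}$. A positive function $a$ is \emph{$r$-slow} if $|\log a_x-\log a_y|\le|x-y|/r$ for all $x,y$.

\begin{lemma}\label{slow}
If $a$ and $b$ are $r$-slow, then so are the functions $p,q,\hat p,\hat q$ in \eqref{pq}. If moreover $r\ge\ell_\alpha$, then, with $C=C(d)$,
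\begin{equation}\label{crude}
q_x\le(Ka)_x+(1+C\ell_\alpha/r)/p_x .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=e^{|z|/r}$. Translation invariance and Lemma~\ref{hp} give $q_{x+z}(a,b)\le q_x(\lambda a,b/\lambda)=\lambda q_x(a,b)$. The other three functions are treated in the same way. By \eqref{sum}, \eqref{corr} and \eqref{pq}, $\hat q_yp_y\le1$. Thus $q\le Ka+K(1/p)$, and it remains to use $\sum_zK(0,z)e^{|z|/r}\le1+C\ell_\alpha/r$.
\end{proof}

For $1\le r\le n$, call a pair $(a,b)$ \emph{$r$-admissible} if $a$ and $b$ are $r$-slow, $b/2\le a\le2b$, and $\sum_xa_x\le r$. This implies $a,b\le Cr^{1-d}$.

\begin{lemma}\label{upper}
Let $(a,b)$ be $r$-admissible and $h>0$. Evaluate $p,q$ at $(h+a,h+b)$.

\noindent (i) There is $C=C(d)$ such that $p_xq_x\le1+C(h+\ell_\alpha/r)$ whenever $h+\ell_\alpha/r\le1/C$.

\noindent (ii) As $(\alpha,h,r)\to(\alpha_0,0,\infty)$ with $\alpha_0>0$, we have $p_xq_x\le m(\alpha_0)^2+o(1)$, uniformly in $n,x,a,b$.
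\end{lemma}

\begin{proof}
(i) By (F2), $p\le2q$, so $p\le\sqrt{2pq}\le1+pq$. Multiply \eqref{crude} by $p_x$ and use this bound.

(ii) Put $a'=h+Ka$ and $b'=h+Kb$. These tend to zero uniformly. By Lemma~\ref{hp} and \eqref{bounds},
\[
\hat p(a',b')\le\hat p(a',2a')=\sqrt2\,\hat p(\sqrt2a',\sqrt2a')\le C,
\]
and likewise for $\hat q$. Lemma~\ref{slow} then gives $p_xq_x=\hat p_x\hat q_x+o(1)$.

Fix $\ell$ and a small $s>0$. Let $B\ni x$ be a cube whose side is a multiple of $\ell$ and is asymptotic to $\sqrt r$. Let $J$ be the matrix $J_\ell$ of $B$, extended by zero. The functions $\hat p,\hat q$ are asymptotically constant on $B$. Put $c=a'+b'-h$. By \eqref{jensen} and \eqref{corr},
\[
s|B|\bigl(\hat p_x\hat q_x-C_\ell s-o(1)\bigr)\le\log\frac{Z_{K+sJ}(a',b')}{Z_K(a',b')}\le\log\frac{Z_{K+sJ}(c,c)}{Z_K(h,h)} .
\]
We estimate the last ratio with \eqref{lip}. Replacing $c$ by $h$ costs $O(r)$, which is $o(|B|)$ as $d\ge3$. Erasing the entries between $B$ and its complement costs $o(|B|)$, and then the complement cancels. Inside $B$, passing to $h=0$ and to the unperiodized $K_{\alpha_0}$ costs $o(|B|)$. So the right side is $|B|(P_\ell(s,0)-P(0)+o(1))$, with pressures taken at $\alpha_0$. Now let $s\downarrow0$, then $\ell\to\infty$, and use Proposition~\ref{block}.
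\end{proof}

\section{Saturated states and electrical networks}\label{s4}

Let $0<h\le1$ and $0<\eps<1$. We say that $(\alpha,h)$ is \emph{$(\eps,r_0)$-saturated} if, for all large $n$,
\begin{equation}\label{sat}
p_xq_x\le(1+\eps)\,m_n^2\qquad\text{at }(h+a,h+b)
\end{equation}
for every $x\in\T_n$ and every pair $(a,b)$ that is $r$-admissible for some $r\in[r_0,n]$. Recall that $p_xq_x=m_n^2$ at $(h,h)$. This section proves the following bound. Its constants depend neither on $h$ nor on $\alpha$.

\begin{theorem}\label{main}
Fluctuations of a saturated state.

\noindent For every $m_0>0$ there are $\eps_0>0$ and $C>1$, depending only on $d$ and $m_0$, with the following property. Suppose that $m(\alpha,h)>m_0$ and that $(\alpha,h)$ is $(\eps_0,r_0)$-saturated, with $r_0\ge\ell_\alpha$. Then, on $\T_n$ with $a=b=h$,
\[
\limsup_{n\to\infty}W_\ell\le m(\alpha,h)^2+\frac C{\sqrt{\log(\ell/r_0)}}\qquad\text{for all }\ell\ge Cr_0 .
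\]
\end{theorem}

\paragraph{Conventions} Assume $(\eps,r_0)$-saturation, with $r_0\ge\ell_\alpha$. Take $n$ so large that \eqref{sat} holds and $m_n>m_0$. We divide $\phi,p,q$ by $m_n$ and multiply all fields, including $h$, by $m_n$. This preserves (F1)--(F3). Now $p=q=1$ at $(h,h)$, and \eqref{sat} reads $p_xq_x\le1+\eps$. Constants $c,C$ may depend on $d$ and $m_0$.

Let $\nu_r$ be the probability vector on $\T_n$ proportional to $(1+|x|/r)^{-d-1}$. For $1\le r\le n$ we have $\nu_r(0)\asymp r^{-d}$ and $\nu_r(|x|>Mr)\le C/M$. We consider a scale $r$ and a mass $T$ with
\begin{equation}\label{range}
r_0/\eps\le r\le\eps n,\qquad0<T\le\sqrt r .
\end{equation}
A real function $u$ is \emph{$B$-regular} if $|u|\le B$ and $|u_x-u_y|\le B|x-y|/r$. A \emph{$B$-weight} is a function $w=T\nu_re^u$ with $u$ $B$-regular. Put $\|u\|_w^2=\sum wu^2$.

We usually omit $B$, which is always fixed before $\eps$. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly in $\alpha,h,n,r_0,r,T$ and in the regular functions and weights involved. We put $o(T)=o(1)T$. For small $\eps$, any two weights with ratio in $[1/2,2]$ correspond to an admissible pair. So do their multiples by a common factor in $(0,1]$.

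Write $\langle\cdot\rangle_c$ for the law of $\phi$ tilted by $e^{2\re c\cdot\phi}\prod|\phi_x|^2$. Let $0\le\pi\le B\nu_r$ and $|\zeta|\le1$. By (F1) and saturation, $\log\langle e^{2\re(\zeta\pi\cdot\phi)}\rangle_h\le\cF(h+B\nu_r)-\cF(h)\le4B$. Taking $\zeta=\pm1,\pm i$, we get
\begin{equation}\label{moment}
\langle e^{|\pi\cdot\phi|}\rangle_h\le4e^{4B}.
\end{equation}

\paragraph{The network} For a weight $w$, put $p^w=p(h+w,h+w)$ and
\[
R^w(x,y):=\partial_{a_y}(q_x-p_x)(h+w,h+w)=2\langle\im\phi_x\im\phi_y\rangle_{h+w} .
\]
This matrix is positive semidefinite. By (F2) its entries are nonnegative, and differentiating Lemma~\ref{hp}(ii) gives the Ward identity $R^w(h+w)=p^w$. Define $H_wu:=R^w(wu)$ and
\begin{align}
\cD_w(u)&:=\sum_xw_xu_x\bigl(p^w_xu_x-(H_wu)_x\bigr)\notag\\
&\phantom{:}=\frac12\sum_{x,y}w_xw_yR^w(x,y)(u_x-u_y)^2+\sum_xw_x(R^wh)_x\,u_x^2 .\label{dir}
\end{align}
This is the Dirichlet form of an electrical network, in which the background field $h$ plays the role of the ground. Its square root is a seminorm.

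\begin{lemma}\label{basic}
Let $w$ be a $B$-weight.

\noindent (i) $p^w\le1+\eps$ and $\sum wp^w\ge\sum w$. Consequently $\sum w|p^w-1|=o(T)$.

\noindent (ii) $H_w$ is self-adjoint for $\|\cdot\|_w$, with spectrum in $[0,1+\eps]$, and $\cD_w(u)\le2\|u\|_w^2$.

\noindent (iii) $H_w$ maps $B$-regular functions to $B'$-regular functions, where $B'=B'(B,d)$.
\end{lemma}

\begin{proof}
Item (i) follows from saturation and from the convexity of $t\mapsto\cF(h+tw)$. For (ii), note that $H_w$ has nonnegative entries and row sums at most $p^w$. For (iii), note that $(H_wu)_x$ is the derivative of $q_x$ at $(h+w,h+w)$ in the direction $(wu,-wu)$. Moving $x$ by $z$ amounts to translating $w$ and $u$. For $|z|\le r$ this changes $w$ and $wu$ by at most $Cw|z|/r$. Now apply (F3).
\end{proof}

Saturation forces $R^w$ to depend on $w$ as a resolvent does.

\begin{lemma}\label{res}
Let $w$ be a weight, let $u,u'$ be regular, and let $|\dot w|\le Bw$. The derivative $\dot R$ of $R^w$ in the direction $\dot w$ satisfies
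\[
(wu')\cdot\dot R\,(wu)=-\sum\dot w\,(H_wu)(H_wu')+o(T).
\]
\end{lemma}

\begin{proof}
By polarization we may take $u'=u$. Put $f=wu$, and evaluate $F,p,q$ at $(h+w+sf,\,h+w-sf)$. Let $\Gamma_x(s)=\sqrt{p_xq_x}$. By (F2) and (F3), this function is even, analytic and bounded by $6$ for $|s|\le1/(2B)$. So
\[
\Gamma_x(s)=p^w_x+\gamma_xs^2+O(|s|^4)
\]
with $\gamma_x$ real. We claim that $\sum w|\gamma|=o(T)$.

For small real $s$, saturation gives $\Gamma_x(s)\le1+\eps$. By Lemma~\ref{basic}(i), the positive part of $\gamma$ satisfies $\sum w\gamma_+\le o(T)/s^2+Cs^2T$. Since $s$ is arbitrary, $\sum w\gamma_+=o(T)$.

For $s=it$ with small real $t$, the fields are $(c,\bar c)$ with $c=h+w+itf$, and $\Gamma_x=|p_x|$. Choose unit complex numbers $\zeta_x$ with $\zeta_xp_x=|p_x|$, and fix $N\ge1$. Convexity at $h$ gives $\cF(c)\ge\cF(h)$. Convexity at $c$, (F1) and saturation then give
\[
2N\sum w|p|\le\cF(c+Nw\zeta)-\cF(c)\le\cF(h+(N+2)w)-\cF(h)\le2(1+\eps)(N+2)\sum w .
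\]
Since $N$ is arbitrary, $\sum w\,\Gamma(it)\le\sum w+o(T)$. Thus $\sum w\gamma\ge-o(T)/t^2-Ct^2T$. Since $t$ is arbitrary, the claim follows.

At $s=0$ we have $\partial_s^2F=-2f\cdot R^wf$. Differentiating in the direction $\dot w$ gives
\[
-2f\cdot\dot Rf=\sum\dot w\,\partial_s^2(p+q).
\]
Also $(p+q)^2=4\Gamma^2+(q-p)^2$ and $q-p=2sH_wu+O(s^2)$. Hence
\[
f\cdot\dot Rf=-\sum\dot w\Bigl[\frac{(H_wu)^2}{p^w}+2\gamma\Bigr].
\]
As $|H_wu|\le Bp^w$, replacing $1/p^w$ by $1$ costs at most $C\sum w|p^w-1|=o(T)$.
\end{proof}

The next lemma says that a potential $H_wu$ has an energy which does not depend on the weight used to measure it.

\begin{lemma}\label{var}
Let $w,w'$ be weights and let $u,u'$ be regular. Put $v=H_wu$ and $E=\sum w\,v(u-v)$. Then
\[
\cD_{w'}(u')\le E+\|u'-v\|_{w'}^2+o(T).
\]
\end{lemma}

\begin{proof}
For $t\in[0,1]$ let $\dot w=w'-w$, $w_t=w+t\dot w$, and
\[
f_t=w(u-v)+w_tv,\qquad e_t=R^{w_t}f_t-v .
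\]
Then $e_0=0$. The $w_t$ are weights, and the functions $f_t/w_t$, $e_t$ and $we_t/w_t$ are regular by Lemma~\ref{basic}(iii). By Lemma~\ref{res} and Lemma~\ref{basic}(ii),
\[
\frac d{dt}\|e_t\|_w^2=2(we_t)\cdot\bigl(\dot Rf_t+R^{w_t}(\dot wv)\bigr)
=-2\sum\dot w\,e_t\,R^{w_t}(we_t)+o(T)\le C\|e_t\|_w^2+o(T).
\]
Gronwall's inequality gives $\|e_1\|_w^2=o(T)$. Since $R^{w'}$ is positive semidefinite,
\[
(w'u')\cdot R^{w'}(w'u')\ge(2w'u'-f_1)\cdot R^{w'}f_1=2\sum w'u'v-\sum w'v^2-E+o(T).
\]
Insert this in the definition of $\cD_{w'}(u')$ and use Lemma~\ref{basic}(i).
\end{proof}

Clearly $E\le\|u\|_w^2/4$. Lemma~\ref{basic} gives $E\ge-o(T)$ and $\cD_w(u)=E+\|u-v\|_w^2+o(T)$. Combining these facts with Lemma~\ref{var}, we obtain
\begin{align}
\|u-H_wu\|_w^2&\le\cD_w(u)+o(T),\label{c1}\\
\cD_{w'}(H_wu)&\le\|u\|_w^2/4+o(T),\label{c2}\\
\cD_{w'}(u)&\le\cD_w(u)+o(T)\qquad\text{if }w'\le w.\label{c3}
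\end{align}

\paragraph{Growth of the conductance} Let $\beta_r(x)=(1-|x|/r)_+$, and let $\Var_r$ denote variance with respect to $\nu_r$. Fix $c_0=c_0(d)>0$ such that $\Var_r(\beta_r)\ge9c_0$ whenever $1\le r\le n/10$. We call $(r,T)$
\[
\text{\emph{stiff} if }\ \cD_{T\nu_r}(\beta_r)\ge c_0T,\qquad\text{\emph{grounded} if }\ \cD_{T\nu_r}(1)\ge T/2 .
\]
The next lemma is a form of Ohm's law. From a nonconstant potential at scale $r$ it builds a much cheaper bump at scale $r/\lambda$.

\begin{lemma}\label{ohm}
For every $\delta>0$ there is $C_\delta$ such that, for any fixed $\lambda\ge C_\delta$ and $\tau\ge C_\delta\lambda^{2-d}$, the following holds when $\eps$ is small enough. If $u\in\{1,\beta_r\}$ and $v=H_{T\nu_r}u$ satisfies $\Var_r(v)\ge\delta$, then $(r/\lambda,\tau T)$ is not stiff.
\end{lemma}

\begin{proof}
In this proof $c,C$ may depend on $\delta$, but not on $\lambda$ or $\tau$.

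\emph{Local coordinates.} The function $v$ is $C$-regular. By the tail bound for $\nu_r$, it varies by at least $\sqrt\delta$ on a ball $\{|x|\le Cr\}$. Average the translates of $v$ over a cube of side about $cr$, with $c$ small. The result has second differences at most $C/r^2$. It has a first difference of size at least $c'/r$, with $c'=c'(\delta)>0$, at a point within distance $Cr$ of the origin. Use a symmetry of the torus to move this point to $0$ and this direction to $e_1$. Then average over the reflections $x_i\mapsto-x_i$, $i\ge2$, and multiply by a bounded constant. We obtain $\Psi_1$, even in $x_2,\dots,x_d$, with $\Psi_1(e_1)-\Psi_1(0)=1/r$. Define $\Psi_2,\dots,\Psi_d$ by permuting coordinates.

The map $\Psi=(\Psi_1,\dots,\Psi_d)$ has $C$-regular components. For fixed small $\eta>0$ and $r\ge1/\eta$, the bound on second differences gives
\begin{equation}\label{coord}
\bigl|r(\Psi(x)-\Psi(y))-(x-y)\bigr|\le C\eta|x-y|\qquad\text{for }|x|,|y|\le\eta r .
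\end{equation}
Each $\Psi_i$ is a linear combination of images of $v$ under symmetries that move the origin by at most $Cr$. The coefficients have absolute sum at most $C$. These symmetries preserve the model and map weights to weights. So \eqref{c2} gives $\cD_w(\Psi_i)\le CT+o(T)$ for every weight $w$.

\emph{Many small bumps.} Let $\rho=r/\lambda$, with $\eta\lambda$ large. Choose at least $c(\eta\lambda)^d$ points $z_j$ in $\{|x|\le\eta r/2\}$, at mutual distances at least $3\rho$. By \eqref{coord}, the balls of radius $1/\lambda$ around the points $\Psi(z_j)$ are disjoint. Discard the one that contains $0\in\R^d$, if there is one. Put
\[
u_j(x)=\bigl(1-\lambda|\Psi(x)-\Psi(z_j)|\bigr)_+ .
\]
Disjointness gives
\[
\sum_j(u_j(x)-u_j(y))^2\le2\lambda^2|\Psi(x)-\Psi(y)|^2,\qquad\sum_ju_j(x)^2\le2\lambda^2|\Psi(x)|^2
\]
for all $x,y\in\T_n$. By \eqref{dir}, $\sum_j\cD_w(u_j)\le2\lambda^2\sum_i\cD_w(\Psi_i)$.

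Take for $w$ a fixed multiple of $T\nu_r$ that dominates all the weights $w_j=\tau T\nu_\rho(\cdot-z_j)$. By the pigeonhole principle and \eqref{c3}, some $j$ satisfies
\[
\cD_{w_j}(u_j)\le C\eta^{-d}\lambda^{2-d}T+o(T).
\]
By \eqref{coord}, $|u_j-\beta_\rho(\cdot-z_j)|\le C\eta$ on $\{|x|\le\eta r\}$. The complement of this ball has $w_j$-mass at most $C\tau T/(\eta\lambda)$. Translation invariance and Lemma~\ref{basic}(ii) now give
\[
\cD_{\tau T\nu_\rho}(\beta_\rho)\le C\eta^{-d}\lambda^{2-d}T+C\Bigl(\eta^2+\frac1{\eta\lambda}\Bigr)\tau T+o(T).
\]
Choose $\eta$ small, then $C_\delta$ large, and then $\eps$ small. The right side is less than $c_0\tau T$.
\end{proof}

\begin{lemma}\label{ground}
There are $\lambda\ge16$, $T_0>0$, an integer $j$, and $\eps_0>0$, depending only on $d$ and $m_0$, such that the following holds for $\eps=\eps_0$. Put $r_k=\lambda^kr_0/\eps_0$ and $T_k=4^kT_0$ for $k\ge1$. For each $k>j$, the pair $(r_k,T_k)$ is grounded when $n$ is large enough. The constant $\eps_0$ may be taken as small as desired once $\lambda$ is fixed.
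\end{lemma}

\begin{proof}
Since $d\ge3$, we can fix $\lambda\ge\max(16,C_{c_0})$ with $C_{c_0}\lambda^{2-d}\le1/4$. We will have $T_0\le1/16$, so $(r_k,T_k)$ satisfies \eqref{range} whenever $r_k\le\eps_0n$. We consider only such $k$. The constant $\eps_0$ is chosen last.

\emph{All pairs are stiff.} Let $w=T_1\nu_{r_1}$. By Jensen's inequality, $\langle e^{2\re w\cdot\phi}\rangle_h\ge1$. So \eqref{moment} gives $w\cdot R^ww\le CT_1^2$. Hence
\[
\cD_w(\beta_{r_1})\ge(9c_0-o(1))T_1-CT_1^2,
\]
and $(r_1,T_1)$ is stiff if $T_0$ is small.

Suppose that $(r_k,T_k)$ is not stiff, with $k\ge2$. By \eqref{c1}, the function $v=H_{T_k\nu_{r_k}}\beta_{r_k}$ is within $\sqrt{c_0}+o(1)$ of $\beta_{r_k}$ in $L^2(\nu_{r_k})$. So $\Var_{r_k}(v)\ge c_0$. By Lemma~\ref{ohm}, $(r_{k-1},T_{k-1})$ is not stiff either. The claim follows by induction.

\emph{Failure to be grounded propagates upwards.} Let $C_1=C_1(d)$ be such that $\nu_{\lambda r}\le C_1\lambda\nu_r$, and put $\delta=1/(100C_1\lambda)$. Fix $j$ with $\lambda^j\ge C_\delta$ and $4^{-j}\ge C_\delta\lambda^{j(2-d)}$. Let $k>j$, write $(r,T)=(r_k,T_k)$, and let $v=H_{T\nu_r}1$. Since $(r_{k-j},T_{k-j})$ is stiff, Lemma~\ref{ohm} gives $\Var_r(v)<\delta$.

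Put $\bar v=\nu_r\cdot v$, so that $\cD_{T\nu_r}(1)=T(1-\bar v)+o(T)$. If $(r,T)$ is not grounded, then $\bar v\ge1/2-o(1)$. Apply Lemma~\ref{var} with $w=T\nu_r$, $u=1/\bar v$, $w'=4T\nu_{\lambda r}$ and $u'=1$. Here $E\le T(1-\bar v)/\bar v$, so
\[
\cD_{4T\nu_{\lambda r}}(1)\le T\,\frac{1-\bar v}{\bar v}+\frac{4TC_1\lambda\delta}{\bar v^2}+o(T)<2T .
\]
Thus $(r_{k+1},T_{k+1})$ is not grounded.

\emph{Very large scales are grounded.} We have $T_kr_k^{-d}\to0$. So $w=T_k\nu_{r_k}\le h$ for all $k$ beyond a value that does not depend on $n$. For such $k$ the Ward identity gives $R^wh\ge p^w/2$. Then \eqref{dir} and Lemma~\ref{basic}(i) give $\cD_w(1)\ge T_k/2$. By the previous step, all smaller $k>j$ are grounded too.
\end{proof}

\paragraph{Proof of Theorem \ref{main}.} Take the constants of Lemma~\ref{ground}. Given $\ell\ge Cr_0$, choose $k>j$ with $r_{k-1}<\ell\le r_k$, and take $n$ large. Write $T=T_k$ and $\nu=\nu_{r_k}$. Then $\log T\ge c\log(\ell/r_0)$ if $C$ is large. Let $\pi$ be the uniform probability on a cube $Q\ni0$ of side $\ell$, so that $\pi\le C\nu$. Put
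\[
f_\nu(s,t)=F(h+s\nu,h+t\nu)-F(h,h),
\]
and define $f_\pi$ in the same way.

\emph{Step 1: a field of one type raises $F$ proportionally.} The even function $u\mapsto f_\nu(Te^u,Te^{-u})$ has second derivative $2\cD_{T\nu}(1)\ge T$ at zero. By (F3), its third derivative is $O(T)$ near zero. So there are constants $u\in(0,\log2)$ and $c_1\in(0,1)$ with
\[
f_\nu(Te^u,Te^{-u})-f_\nu(T,T)\ge c_1T .
\]
Let $0<t\le s$, $z=\sqrt{s/t}$ and $c=h+\sqrt{st}\,\nu$. Then $h+s\nu\le zc$ and $h+t\nu\ge c/z$. By (F2), $q(h+s\nu,h+t\nu)\le z\,q(c,c)$. This says that
\[
\partial_tf_\nu(s,t)\le\frac d{dt}f_\nu(\sqrt{st},\sqrt{st}).
\]
Integrating, we get $f_\nu(s,t)-f_\nu(s,0)\le f_\nu(\sqrt{st},\sqrt{st})$. With $s=Te^u$ and $t=Te^{-u}$, this gives $f_\nu(2T,0)\ge c_1T$.

\emph{Step 2: the opposite magnetization stays bounded.} The function $f_\nu(\cdot,0)$ is concave, with slope at most $1$. By Step 1, its slope at $T'=c_1T/2$ is at least $c_1/4$. Thus, at the fields $(h+T'\nu,h)$, we have $\nu\cdot p\ge c_1/4$ and $p\le1$. Hence $p_x\ge c$ at some $x$ with $|x|\le Cr_k$. By Lemma~\ref{slow}, $p\ge c$ on all of $Q$, with a smaller $c$. Then \eqref{crude} and $m_n>m_0$ give $q\le C$ on $Q$. Choose $S=cT$ with $S\pi\le T'\nu$. By monotonicity,
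\begin{equation}\label{qb}
\partial_tf_\pi(S,0)\le C .
\end{equation}

\emph{Step 3: the variance.} Let $M(s,t)=\partial_s\partial_tf_\pi(s,t)$. By (F2), $M$ is symmetric, nonnegative, and nonincreasing in each variable. Therefore
\[
I(t):=f_\pi(t,t)-2f_\pi(t,0)=\iint_{[0,t]^2}M\le2\int_0^ts\,M(s,0)\,ds .
\]
By Fubini's theorem and \eqref{qb},
\[
\int_0^S\frac{I(t)}{t^2}\,dt\le2\int_0^SM(s,0)\,ds\le C .
\]
The function $I$ is convex, because $f_\pi(t,t)$ is convex and $f_\pi(t,0)$ is concave. So $I(t)/t$ is nondecreasing, and $I(t)/t\le C/\log S$ for $t\le1$.

On the other hand, $f_\pi(s,t)=\log\langle e^{s\pi\cdot\phi+t\pi\cdot\bar\phi}\rangle_h$. By \eqref{moment}, its third derivatives are bounded in a fixed neighbourhood of the origin. So $I(t)\ge M(0,0)t^2-Ct^3$ for small $t$. The choice $t=c/\sqrt{\log S}$ gives $M(0,0)\le C/\sqrt{\log S}$.

We now undo the normalization. By the formula for $F$,
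\[
m_n^2M(0,0)=\pi\cdot K\pi+\sum_{x,y}(K\pi)_x(K\pi)_y\bigl(g(x,y)-\hat p_x\hat q_y\bigr).
\]
All terms are nonnegative, and $K\pi\ge c\pi$ because $\ell\ge\ell_\alpha$. Also $\hat p_x=\hat q_x\le m_n\le2$, by \eqref{sum} and \eqref{corr}. Translation invariance gives
\[
W_\ell\le\sum_{x,y}\pi_x\pi_y\,g(x,y)\le m_n^2+\frac C{\sqrt{\log S}} .
\]
Since $\log S\ge c\log(\ell/r_0)$, the theorem follows. \qed

\section{Proofs of the main theorems}\label{s5}

\paragraph{The limit measures} By \eqref{bounds}, $G_\Lambda(\sigma(x)=y)\le e^{-\alpha\|x-y\|^2}$ for every box $\Lambda$ and all $x,y$. So the laws of $\sigma(x)$ and $\sigma^{-1}(x)$ are tight. It follows that $\cM^\alpha$ is nonempty and that its elements are carried by permutations. They are translation invariant because of the averaging. For finite $\Delta\subset\Lambda$, the conditional law of $\sigma$ on $\Delta$, given its values elsewhere, depends only on the set $\sigma(\Delta)$. This set is a function of finitely many coordinates, so the Gibbs property passes to the limit. Finally, the event $\{|\gamma_0|>k\}$ is open and closed. Its probability under $\mu\in\cM^\alpha$ is therefore a limit point of the expected fraction of sites of $\Lambda_n$ on cycles longer than $k$.

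\paragraph{Continuity of the condensate. Proof of Theorem \ref{t1}.} We know that $m$ is upper semicontinuous. Suppose that it is not lower semicontinuous at $\alpha_0$. Then $m_*=m(\alpha_0)>0$, and there are $\delta>0$ and $\alpha_k\to\alpha_0$ with $m(\alpha_k)<m_*-\delta$. Let $\eps_0$ be given by Theorem~\ref{main} with $m_0=m_*/2$. Decrease $\delta$ so that $\delta<m_*/4$ and
\[
m_*^2+\delta\le(1+\eps_0)(m_*-2\delta)^2 .
\]
For each fixed $h>0$, $m(\alpha_k,h)\to m(\alpha_0,h)\ge m_*$. By \eqref{mh} and continuity in $h$, there are positive $h_k\to0$ with $m(\alpha_k,h_k)=m_*-\delta$ for all large $k$.

By Lemma~\ref{upper}(ii) there is $r_0$, independent of $k$, such that $(\alpha_k,h_k)$ is $(\eps_0,r_0)$-saturated for all large $k$. We may assume $r_0\ge\ell_{\alpha_k}$. Theorem~\ref{main} and \eqref{sandwich} give, at the temperature $\alpha_0$,
\[
D^-_\ell\le(m_*-\delta)^2+\frac C{\sqrt{\log(\ell/r_0)}}\qquad(\ell\ge Cr_0).
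\]
As $\ell\to\infty$, this contradicts Proposition~\ref{block}. \qed

\paragraph{Cycles and condensate. Proof of Theorem \ref{t2}.}\

(i) This follows from \eqref{sandwich} and Proposition~\ref{block}.

(ii) We work in $\Lambda_n$. Fix $k\ge2$ and $0<t<1$. In each cycle of length greater than $k$, mark an even number of jumps, and give each mark a weight $t$. A cycle $\gamma$ then contributes a factor of at least $\frac12(1+t)^{|\gamma|}$.

Erase the marked jumps. In each cycle that has been cut, reverse every second arc, leaving unchanged the arc that contains the lexicographically first site of the cycle. We obtain a bijection from $\Lambda_n\setminus X$ to $\Lambda_n\setminus Y$. Each erased jump joins two ends of arcs or two starts of arcs. So the erased jumps split $X$ into pairs and $Y$ into pairs. The bijection and the pairs determine the marked permutation. Since $K$ is symmetric,
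\begin{equation}\label{cut}
Z\;G_{\Lambda_n}\Bigl[\prod_{|\gamma|>k}\tfrac12(1+t)^{|\gamma|}\Bigr]\le\sum Z[X,Y]\prod_{\text{pairs }\{x,y\}}tK(x,y),
\end{equation}
where the sum is over $X$, $Y$ and their pairings.

Fix such data, with $|X|=|Y|=2j$. On the bipartite graph, superpose a matching counted by $Z[X,Y]$ and one counted by $Z$. The union contains $2j$ disjoint paths from $X$ to $Y$. Together with the pairs, these paths form closed chains in which pairs of $X$ and pairs of $Y$ alternate. So each chain has an even number of paths. Exchange the two matchings along every second path of each chain, according to a fixed rule. This operation is injective and preserves weights. Hence
\[
Z[X,Y]\,Z\le\sum_{X_1,Y_1}Z[X_1,Y_1]\,Z[X\setminus X_1,Y\setminus Y_1],
\]
where $X_1\subset X$ and $Y_1\subset Y$ contain one element of each pair. For sets $X_2,Y_2$ of size $j$, formula \eqref{wick} and the Cauchy--Schwarz inequality give
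\begin{equation}\label{cs}
Z[X_2,Y_2]\le\bigl(Z[X_2,X_2]\,Z[Y_2,Y_2]\bigr)^{1/2}\le\kappa^{-j}Z .
\end{equation}
Now sum over the partners of the points of $X_1$ and $Y_1$, using $\sum_yK(x,y)\le1$. The right side of \eqref{cut} is at most $Z(t/\sqrt\kappa,t/\sqrt\kappa)$. Jensen's inequality gives
\[
\mu(|\gamma_0|>k)\Bigl(\log(1+t)-\frac{\log2}k\Bigr)\le P(t/\sqrt\kappa)-P(0).
\]
Let $k\to\infty$, divide by $t$, and let $t\downarrow0$.

(iii) Write $m=m(\alpha)>0$. We work in $\Lambda_n$ with $a=b=0$. Put $\psi_x=1/\phi_x$, and let $\psi_Q$ be its average over a cube $Q$. By \eqref{wick}, for $x\ne x'$ and $y\ne y'$,
\[
\langle\psi_x\bar\psi_y\rangle_0=g(x,y),\qquad\langle\psi_x\psi_{x'}\bar\psi_y\bar\psi_{y'}\rangle_0=Z[\{x,x'\},\{y,y'\}]/Z .
\]
Let $L$ be a multiple of $2\ell$. Inside each cube $B$ of the tiling of side $L$, group the cubes of side $\ell$ into adjacent pairs $(Q,Q')$. Let $S_B$ be the average of $\psi_Q\psi_{Q'}$ over these pairs.

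The average of $\langle|\psi_Q-\psi_B|^2\rangle_0$ over all $B$ and all small cubes $Q\subset B$ is $W_\ell-W_L+o(1)$ as $n\to\infty$. By (i) and the Cauchy--Schwarz inequality, we can fix $\ell$ so that for every $L$ and all large $n$, on average over $B$,
\[
\langle|S_B-\psi_B^2|\rangle_0\le m^2/4,\qquad\langle|\psi_B|^2\rangle_0\ge3m^2/4 .
\]
Then $\langle|S_B|^2\rangle_0\ge m^4/4$ on average over $B$.

Now $\langle|S_B|^2\rangle_0$ is an average of the ratios $Z[\{x,x'\},\{y,y'\}]/Z$, where $(x,x')$ and $(y,y')$ each run over a pair of adjacent cubes. By \eqref{cs}, the terms in which the two pairs of cubes coincide contribute $O(L^{-d})$. In the other terms the four sites are distinct, and there are two arcs from $\{y,y'\}$ to $\{x,x'\}$. Reverse the arc that ends at $x'$. Then close the arcs with the jump from $x$ to $x'$ and a jump between $y$ and $y'$. This map is injective, so
\[
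Z[\{x,x'\},\{y,y'\}]/Z\le C_\ell\,G_{\Lambda_n}(x\text{ and }y\text{ lie on the same cycle}).
\]
Cycles of length at most $k$ contribute $O(kL^{-d})$ to the average over $y$. Letting $n\to\infty$ and then $L\to\infty$, we get $\mu(|\gamma_0|>k)\ge m^4/(8C_\ell)$ for every $k$. \qed

\paragraph{The critical point. Proof of Theorem \ref{t3}.} By Theorem~\ref{t2}, $\cO=\{m>0\}$. This set is open by Theorem~\ref{t1}. By Propositions~\ref{high} and~\ref{low} below, it is bounded and contains all small $\alpha>0$. At a positive boundary point we have $m(\alpha_c)=0$, and $m(\alpha)\to0$ as $\alpha\to\alpha_c$. Items (i) and (ii) follow from Theorem~\ref{t2}(ii) and translation invariance.

For (iii) we use a differential inequality of the kind familiar from the Ising model. Work on $\T_n$ with $a=b=0$, and let $x\ne x'$ and $y\ne y'$. Regard $x,x'$ as vertices of the first copy of $\T_n$, and $y,y'$ as vertices of the second. Superpose two matchings whose uncovered sets partition these four vertices. The union contains two paths joining them. Let $A_1,A_2,A_3$ be the total weights of the unions in which $x$ is joined to $y$, $y'$, $x'$ respectively, with a factor $2$ for each loop that is not a double edge. The parity of the paths gives
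\[
Z[\{x,x'\},\{y,y'\}]\,Z=A_1+A_2,
\]
\[
Z^2g(x,y)g(x',y')=A_1+A_3,\qquad Z^2g(x,y')g(x',y)=A_2+A_3 .
\]
It follows that
\[
\Bigl|\frac{\partial g(x,y)}{\partial K(x',y')}\Bigr|=\frac{|A_2-A_3|}{Z^2}\le g(x,y')g(x',y).
\]
If $x=x'$ or $y=y'$, the derivative equals $-g(x,y')g(x',y)$. Summing, we get $|\chi_n'(\alpha)|\le C\chi_n(\alpha)^2$ near $\alpha_c$. So $1/\chi_n$ is Lipschitz there, uniformly in $n$. For $\alpha\in\cO$, the bound $\chi_n\ge\ell^dW_\ell$ and Theorem~\ref{t2}(i) give $\chi_n(\alpha)\to\infty$. Since $\alpha_c$ lies in the closure of $\cO$, we conclude that $\limsup_n1/\chi_n(\alpha)\le C|\alpha-\alpha_c|$ near $\alpha_c$. \qed

\section{Bounds on the critical temperature}\label{s6}

\subsection{High temperature}

The following is the cycle-counting bound of \cite{GRU}, which is also used in \cite{AFGL}.

\begin{proposition}\label{high}
If $\varrho:=\sum_{x\ne0}e^{-\alpha\|x\|^2}<1$, then $\theta(\mu)=0$ for every $\mu\in\cM^\alpha$.
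\end{proposition}

\begin{proof}
Replacing a given cycle by fixed points shows that its probability is at most its Gibbs weight. The cycles of length $k\ge2$ through a given site have total weight at most $\varrho^k$.
\end{proof}

\subsection{Low temperature}

At low temperature saturation holds for an elementary reason, so Theorem~\ref{main} also produces the ordered phase.

\begin{proposition}\label{low}
$m(\alpha)\to1$ as $\alpha\downarrow0$.
\end{proposition}

\begin{proof}
Let $K'$ be a nonnegative, symmetric, translation invariant matrix on $\T_n$, with row sums $\varsigma\in[1/2,1]$. At $a=b=h$, \eqref{sum} and \eqref{corr} give
\[
0\le1-h\hat p-\varsigma\hat p^2\le\frac{\hat p}h\max K' .
\]
So $\hat p\le\varsigma^{-1/2}$, and in particular $m\le1$. As $\max K'\to0$, $\hat p$ converges to the positive root of $\varsigma z^2+hz=1$. Moreover $h^2\le Z_{K'}(h,h)^{1/n^d}\le h^2+\varsigma$. Integrating $2\hat p$ down from large $h$, we see that $n^{-d}\log Z_{K'}(h,h)$ has a limit depending only on $\varsigma$, as $\max K'\to0$ and $h\to0$. By scaling,
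\begin{equation}\label{mf}
n^{-d}\log Z_{K'}(h,h)\longrightarrow\log\varsigma+\text{const}.
\end{equation}

Let $\eps_0$ be given by Theorem~\ref{main} with $m_0=1/2$. Suppose that $\alpha_k\to0$ and $m(\alpha_k)<1-\delta$. We may assume that $\delta<1/4$ and $1+\delta\le(1+\eps_0)(1-2\delta)^2$. For fixed $h>0$, $m(\alpha_k,h)\to(h+\sqrt{h^2+4})/2>1$. So there are positive $h_k\to0$ with $m(\alpha_k,h_k)=1-\delta$ for all large $k$.

By Lemma~\ref{upper}(i), $(\alpha_k,h_k)$ is $(\eps_0,C\ell_{\alpha_k})$-saturated for large $k$, with $C$ independent of $k$. By Theorem~\ref{main} there is $N$, independent of $k$, such that $\ell=\lceil N\ell_{\alpha_k}\rceil$ satisfies
\begin{equation}\label{last}
\limsup_{n\to\infty}W_\ell\le1-\delta .
\end{equation}

Let $J(x,y)$ be $\ell^{-2d}$ times the number of cubes of side $\ell$ that contain both $x$ and $y$. This matrix is translation invariant and has row sums $1$. It satisfies $J\le AK_{\alpha_k}$, with $A=A(N,d)$. Also $n^{-d}\sum Jg=W_\ell+o(1)$ as $n\to\infty$. Apply \eqref{jensen} with a small negative parameter $-s$, and apply \eqref{mf} to $K_{\alpha_k}$ and to $K_{\alpha_k}-sJ$. Letting $n\to\infty$ and then $k\to\infty$, we obtain from \eqref{last}
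\[
\log(1-s)\ge-s(1-\delta)-A^2s^2 .
\]
This is false for small $s>0$.
\end{proof}

\end{document}
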